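# Splendid equivalences are the derived equivalences defined over the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two $p$-blocks of finite groups are splendidly Rickard equivalent if and only if the corresponding blocks of the spherical group rings are Morita equivalent. Hence Rickard's splendid form of Broué's conjecture is equivalent to its analogue over the sphere. Every splendid Rickard equivalence lifts uniquely to an equivalence of spectral Mackey 2-motives, so it acts on all $p$-adic Mackey 2-functors, on Mackey algebras and on genuine equivariant spectra. The converse rests on an extension of the Segal conjecture to arbitrary actions of $p$-groups on finite spectra.

## 1. Introduction

Fix a prime $p$ and finite groups $G,H$. Let $k$ be a finite field of characteristic $p$ that splits all their subgroups, and put $\mathcal O=W(k)$. Let $\mathbb S$ be the étale extension of the $p$-complete sphere $\mathbb S_p$ with $\pi_0\mathbb S=\mathcal O$. A block $b$ of $kG$ determines a direct factor $\mathbb S[G]b$ of the ring spectrum $\mathbb S[G]$.

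A *splendid Rickard complex* between blocks $kGb$ and $kHc$ is a bounded complex $C$ of $p$-permutation bimodules, projective on each side, with homotopy equivalences of complexes of bimodules
$$C\otimes_{kH}C^*\simeq kGb,\qquad C^*\otimes_{kG}C\simeq kHc .$$
Broué's conjecture, in Rickard's form [Ri], predicts such a complex between a block with abelian defect group and its Brauer correspondent.

Balmer and Dell'Ambrogio [BD] showed that permutation bimodules form the cohomological quotient of the bicategory of Mackey 2-motives, and that each block $b$ lifts to a motive $(G,\hat b)$. This lifts the blocks, but not the equivalences between them. Dell'Ambrogio [De] raises the problem of deciding when motives are equivalent, and expresses the hope that block equivalences can be found in the motivic world.

### Previous results

- Rognerud [Ro2] proved that splendid Rickard equivalences induce derived equivalences between blocks of *cohomological* Mackey algebras.
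- Bouc asked whether Broué's conjecture holds for the full $p$-local Mackey algebras [Ro1, Question 1.1]. Rognerud proved this for principal blocks of $p$-nilpotent groups and for blocks of defect one.
- Treumann [Tr, §1.11] asked whether derived equivalences of blocks lift to $p$-adic $K$-theory.
- Feng, Treumann and Yuan [FTY] formulated Broué's conjecture over the sphere. They proved it for *cyclic* defect groups, by lifting Rouquier's complex, and showed that it implies Broué's original conjecture.

### New results

Section 2 defines a category $\mathcal C(G,H)$ of finite genuine $(G\times H)$-spectra, a composition $\circ$, and the unit $1_b$ of a block. These form a stable enhancement of the Hom categories of Mackey 2-motives.

**Theorem A.** *For blocks $kGb$ and $kHc$, with arbitrary defect groups, the following are equivalent.*

1. *They are splendidly Rickard equivalent.*
2. *There are $X\in\mathcal C(G,H)$ and $Y\in\mathcal C(H,G)$ with $X\circ Y\simeq 1_b$ and $Y\circ X\simeq 1_c$.*
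3. *The $\mathbb S$-algebras $\mathbb S[G]b$ and $\mathbb S[H]c$ are Morita equivalent, that is, their module $\infty$-categories are $\mathbb S$-linearly equivalent.*

*More precisely, every splendid Rickard complex lifts to an $X$ as in (2), uniquely up to isomorphism. A two-sided tilting complex over $k$ lifts to an invertible bimodule over $\mathbb S$ if and only if it is isomorphic, in the derived category, to a splendid Rickard complex.*

Condition (3) mentions neither subgroups nor permutation modules. Nevertheless, by Theorem A and Puig's theorem on splendid equivalences [Pu], the Morita class of $\mathbb S[G]b$ determines the defect group and the fusion system of $b$.

**Corollary B.** *A splendid Rickard equivalence between $kGb$ and $kHc$ induces:*

1. *an equivalence $K^b(\mathcal M(G)\hat b)\simeq K^b(\mathcal M(H)\hat c)$ for every $\mathcal O$-linear idempotent-complete Mackey 2-functor $\mathcal M$, cohomological or not;*
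2. *a derived equivalence between the corresponding blocks of the $p$-local Mackey algebras;*
3. *an equivalence between the corresponding blocks of genuine $G$-spectra and genuine $H$-spectra;*
4. *a Morita equivalence between $R[G]b$ and $R[H]c$ for every $\mathbb S$-algebra $R$, for instance $p$-adic $K$-theory with coefficients $\mathcal O$.*

*Moreover, the Mackey 2-motives $(G,\hat b)$ and $(H,\hat c)$ are equivalent if and only if the blocks are splendidly Morita equivalent.*

We do not prove Broué's conjecture itself. But Bouc's question and the spherical conjecture now have positive answers wherever the splendid conjecture is known, for example for symmetric groups [CR].

The implication (3)⇒(1) needs a new result in homotopy theory.

**Theorem C.** *Let a finite $p$-group $P$ act, in any homotopy coherent way, on a finite $p$-complete spectrum $Y$.*

1. *The proper Tate construction $\Phi^PY$ is a finite $p$-complete spectrum. For $P=C_p$ this is $Y^{tC_p}$.*
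2. *$Y$ lies in the thick subcategory generated by permutation spectra if and only if its restriction to every cyclic subgroup does.*

The recent extensions of the Segal conjecture in [BS, Su, Ni2] concern trivial actions on large spectra, or norms. In Theorem C the action is arbitrary. The condition in (2) can fail, for instance for $p$-adic powers of representation spheres.

Sections 2–3 prove the lifting theorem, Sections 4–6 prove Theorem C, and Section 7 proves the converse. Standard facts about equivariant spectra are taken from [LMS].

## 2. Spectral Mackey 2-motives

For a finite group $\Gamma$, let $\mathrm{Sp}^\Gamma$ be the $\infty$-category of $\mathbb S$-modules in genuine $\Gamma$-spectra. Write $uX$ for the underlying spectrum with $\Gamma$-action. For a finite $\Gamma$-set $T$ put $\mathbb ST=\mathbb S\otimes\Sigma^\infty T_+$. Then
$$\pi_n\operatorname{map}(\mathbb ST,\mathbb ST')=\underline\pi_n(T\times T'),$$
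where $\underline\pi_n$ is the $n$th homotopy Mackey functor of $\mathbb S$. It is zero for $n<0$, the Burnside functor over $\mathcal O$ for $n=0$, and finite for $n>0$.

Call a Mackey functor $J$ *inner* if $C_\Gamma(K)$ acts trivially on $J(\Gamma/K)$ for all $K\le \Gamma$. Each $\underline\pi_n$ is inner, because $\mathbb S$ is inflated from the trivial group. Subquotients of inner functors are inner.

Fix a family of $p$-subgroups of $\Gamma$, and define:

- $\mathcal H$: the retracts of the objects $\mathbb ST$, where $T$ has stabilizers in the family;
- $\mathcal C$: the thick subcategory generated by $\mathcal H$;
- $\mathcal B$: the homotopy category of $\mathcal H$, an idempotent-completed Burnside category;
- $\mathcal P$: the summands of the corresponding permutation modules $kT$.

We write $\mathcal C(\Gamma)$, etc., for the family of all $p$-subgroups. We write $\mathcal C(G,H)$, etc., for the family of $p$-subgroups of $G\times H$ that meet both factors trivially. Bimodules are regarded as $(G\times H)$-objects.

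The functor $\ell=\pi_0u(-)/p\colon\mathcal B\to\mathcal P$ is the linearization of [BD]. A Mackey functor $J$ defines a $\mathcal B$-bimodule by $J(\mathbb ST,\mathbb ST')=J(T\times T')$, and this construction is exact in $J$.

By Thévenaz and Webb [TW], the simple Mackey functors over $k$ are
$$S_{K,V}(T)=\operatorname{Tr}_1^{W}\bigl(k[T^K]\otimes_kV\bigr),$$
where $W=N_\Gamma(K)/K$ and $V$ is a simple $kW$-module. The associated $\mathcal B$-bimodule vanishes unless $K$ is a $p$-group. In that case it factors through $\ell$, as
$$S_{K,V}(M,M')=\operatorname{Tr}_1^W\bigl(\operatorname{Hom}_k(M,M')(K)\otimes_k V\bigr).\tag{2.1}$$
Here $(-)(K)$ is the Brauer construction.

The Burnside functor surjects onto $T\mapsto(kT)^\Gamma$. Let $J_1$ be the kernel. Thus $\ell$ is full, with kernel the ideal $J_1$ of $\mathcal B$. Refine the chain $J_1\supset p\underline\pi_0\supset p^2\underline\pi_0\supset\cdots$ to a chain $J_1\supset J_2\supset\cdots$ with simple quotients. By (2.1), we have in $\mathcal B$
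$$J_1J_m+J_mJ_1\subset J_{m+1}.\tag{2.2}$$
So $J_1$ lies in the radical and idempotents lift. Hence $\ell$ is a bijection on isomorphism classes.

We have $\mathcal C=\operatorname{Perf}(\Lambda)$, where $\Lambda$ is the connective endomorphism ring spectrum of the sum of the orbits. Base change along $\Lambda\to\pi_0\Lambda\to\pi_0\Lambda/J_1$ gives exact functors
$$\mathcal C\xrightarrow{\,w\,}K^b(\mathcal B)\longrightarrow K^b(\mathcal P).$$
We call the composite $\ell$ again.

**Lemma 2.1.** *If $\ell X\simeq0$ then $X\simeq 0$. If $\ell X$ is homotopy equivalent to a module in degree zero, then $X\in\mathcal H$.*

*Proof.* By Nakayama's lemma, base change to $\pi_0\Lambda/J_1$ detects the lowest nonzero homotopy group of a perfect $\Lambda$-module. This proves the first claim. In the second case it shows that $X$ and its $\Lambda$-dual are connective, so $X$ is projective. ∎

**Composition.** For an $H$-free $X\in\mathrm{Sp}^{G\times H}$ and any $Y\in\mathrm{Sp}^{H\times K}$, inflate both to $G\times H\times K$ and put
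$$X\circ Y=(X\otimes Y)^H.$$
This is associative by the projection formula, and the biset $H$ gives the unit $\mathbb SH$. The Adams isomorphism gives
$$u(X\circ Y)\simeq uX\otimes_{\mathbb S[H]}uY,\qquad \mathbb ST\circ\mathbb ST'\simeq\mathbb S[T\times_HT'].$$
The second equivalence is adjoint to the transfer along $T\times T'\to T\times_HT'$. It is natural in spans, because $H$ acts freely. Thus the categories $\mathcal B(G,H)$, with $\circ$, are full subcategories of the Hom categories of $\mathcal O$-linear Mackey 2-motives in the biset model [BD, Theorem 1.4].

An exact functor on $\mathcal C$ is determined by its restriction to $\mathcal H$. If it sends $\mathcal H$ into an ordinary category, it is determined by the induced functor on $\mathcal B$. Consequently
$$\ell(X\circ Y)\simeq\ell X\otimes_{kH}\ell Y,\qquad \ell(X^*)\simeq(\ell X)^*,\qquad k\otimes_{\mathbb S}uX\cong\ell X\ \text{ in }D(k\Gamma),\tag{2.3}$$
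and $w$ also preserves composition.

**Block units.** The ring $\pi_0\operatorname{End}(\mathbb SG)$ is the crossed Burnside algebra. It is commutative, finite over $\mathcal O$, and surjects onto $Z(kG)$ [BD, §7]. So exactly one primitive idempotent $\hat b$ maps to $b$. Put $1_b=\hat b\,\mathbb SG$.

For a Sylow $p$-subgroup $S$, the span $G\leftarrow G\times_SG\to G$ maps to the unit $[G:S]$. It therefore acts invertibly on $1_b$, so $1_b$ is a retract of $\mathbb S[G\times_SG]$. Thus
$$1_b\in\mathcal H(G,G),\qquad \ell1_b=kGb,\qquad u1_b=\mathbb S[G]b.$$
The block of $\mathrm{Sp}^G$ belonging to $b$ is the direct factor $1_b\circ\mathrm{Sp}^G$.

## 3. Lifting splendid equivalences

In this section $\Gamma=G\times H$, and $C$ is a bounded complex in $\mathcal P(G,H)$ such that

> $(*)$ $\operatorname{End}_{kG}(C)$ is homotopy equivalent, as a complex of $kH$-modules, to a module in degree zero.

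Every splendid Rickard complex satisfies $(*)$.

**Lemma 3.1.** *If $J$ is a simple inner Mackey functor, the complex $J(C,C)$ has cohomology only in degree zero.*

*Proof.* Write $J=S_{K,V}$. By (2.1), the complex is zero unless $K$ is the graph $Q_\alpha$ of a homomorphism $\alpha\colon Q\to G$ from a $p$-subgroup $Q\le H$. Put $Z=C_G(\alpha Q)=N_\Gamma(K)\cap G$. It embeds as a normal subgroup of $W$. It centralizes $K$, so it acts trivially on $V$.

Let $M$ be a $p$-permutation $k\Gamma$-module that is projective over $kG$. Then $M(K)$ is projective over $kZ$, so
$$\operatorname{Tr}_1^W(M(K)\otimes V)=\operatorname{Tr}_1^{W/Z}\bigl(M(K)^Z\otimes V\bigr).\tag{3.1}$$
The inclusion $M^G\subset M$ induces a natural $N_H(Q)$-equivariant map
$$(M^G)(Q)\longrightarrow\Bigl(\bigoplus_{\alpha'\colon Q\to G}M(Q_{\alpha'})\Bigr)^G.$$
This is an isomorphism. It suffices to check this for $M=kT$ with $G$ acting freely on $T$, where it is the bijection
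$$(T/G)^Q=\coprod_{[\alpha']}T^{Q_{\alpha'}}/C_G(\alpha'Q).\tag{3.2}$$
Here $[\alpha']$ runs over $G$-conjugacy classes. So $M(K)^Z$ is naturally a direct summand of $(M^G)(Q)$, as a $k[W/Z]$-module.

Apply this to the terms of $E=\operatorname{End}_k(C)$. By $(*)$, the complex $E(K)^Z$ is homotopy equivalent to a module in degree zero. By (2.1) and (3.1), $J(C,C)$ is its image under an additive functor. ∎

**Proposition 3.2.** *There is $X\in\mathcal C(G,H)$ with $\ell X\simeq C$, and it is unique up to isomorphism.*

*Proof.* First we lift to $K^b(\mathcal B)$. Lift the terms of $C$ to $\mathcal B$, and lift its differential to a map $d$. Then $d^2\in J_1$.

Suppose $d^2\in J_m$. Its class in $(J_m/J_{m+1})(C,C)$ is a 2-cocycle. By Lemma 3.1 there is $h\in J_m$ of degree one with $d^2\equiv dh+hd$ modulo $J_{m+1}$. By (2.2), $(d-h)^2\in J_{m+1}$. These corrections converge $p$-adically and give a complex $\tilde C$ over $\mathcal B$.

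Next we lift along the Postnikov tower of $\Lambda$. The map $\tau_{\le n}\Lambda\to\tau_{\le n-1}\Lambda$ is a square-zero extension by $\Sigma^n\pi_n\Lambda$ [Lu, §7.4.1]. By the obstruction theory for modules over such extensions (see [Ba]), a lift of $\tilde C$ to $\tau_{\le n-1}\Lambda$ extends one step further if a class in
$$\operatorname{Ext}^{n+2}_{\pi_0\Lambda}\bigl(\tilde C,\ \tilde C\otimes_{\pi_0\Lambda}\pi_n\Lambda\bigr)=H^{n+2}\bigl(\underline\pi_n(\tilde C,\tilde C)\bigr)$$
vanishes. This group is zero, by Lemma 3.1 applied to the composition factors of $\underline\pi_n$. The limit of the successive lifts is a bounded below $\Lambda$-module $X$ whose base change to $\pi_0\Lambda$ is $\tilde C$. It is perfect because $\tilde C$ is.

If $X'$ is another lift, we lift the identity of $C$ to a map $X\to X'$ through the same two towers. The obstructions lie in $H^1\bigl((J_m/J_{m+1})(C,C)\bigr)$ and in $H^{n+1}\bigl(\underline\pi_n(wX,wX')\bigr)$. These groups vanish by Lemma 3.1. The resulting map is an equivalence by Lemma 2.1. ∎

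**Proof of (1)⇒(2)⇒(3) in Theorem A.** Lift a splendid Rickard complex $C$ to $X$. By (2.3), $\ell(X\circ X^*)\simeq kGb$. By Lemma 2.1, $X\circ X^*$ lies in $\mathcal H$. It is therefore isomorphic to $1_b$, which has the same linearization. Likewise $X^*\circ X\simeq1_c$. The summands of $X$ outside the blocks $\hat b,\hat c$ vanish by Lemma 2.1. This proves (2). Applying $u$ to (2) gives (3). ∎

**Proof of Corollary B.** The complexes $wX$ and $wX^*$ are mutually inverse complexes of morphisms of Mackey 2-motives. Every Mackey 2-functor extends to motives [BD], which gives (1).

The category $\mathcal B(G)$ is the category of finitely generated projective modules over the $p$-local Mackey algebra, and its blocks are detected by $\ell$ [TW; Ro1, §3]. So $wX\circ-$ gives (2), by Rickard's Morita theorem. The functors $X\circ-$ and $uX\otimes_{\mathbb S[H]}-$ give (3) and (4).

Finally, a splendid Morita bimodule lifts to $\mathcal B(G,H)$ and gives an equivalence of motives. Conversely, the linearization of an equivalence of motives is a $p$-permutation Morita bimodule. ∎

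## 4. Steenrod operations as differential operators

In Sections 4–6, spectra are $\mathbb S_p$-modules. *Finite* means perfect. Equivalently, a finite spectrum is bounded below and $p$-complete, with finite total mod $p$ homology. A *$\Gamma$-spectrum* is a functor from $B\Gamma$, unless we call it genuine. Homology and cohomology have coefficients in $\mathbb F_p$, and $\mathcal A$ is the Steenrod algebra.

Let $V$ be elementary abelian of rank $n\ge1$. Write
$$R_0=H^*(V)=\Lambda(y_1,\dots,y_n)\otimes S,\qquad S=\mathbb F_p[x_1,\dots,x_n].$$
For $p=2$, omit all exterior variables throughout. Let $e\in S$ be the product of the nonzero linear forms, and put $R=R_0[e^{-1}]$. An *$R$-$\mathcal A$-module* is a graded module over $R$ and over $\mathcal A$ satisfying the Cartan formula.

Let $U$ be the sum of the nontrivial complex characters of $V$. For a finite $V$-spectrum $Y$, put
$$t_VY=\lim_j\,(S^{-jU}\otimes Y)_{hV},\qquad M_V(Y)=H^*(Y_{hV})[e^{-1}].$$
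The module $M_V(Y)$ is finitely generated over $R$. It is the colimit of the cohomology groups of the tower.

**Proposition 4.1.** *There is an exact functor $N$ on $R$-$\mathcal A$-modules with the following properties. For finite-dimensional $\mathcal A$-modules $F$, we have $N(M\otimes F)\cong N(M)\otimes F$. For every finite $V$-spectrum $Y$, the spectrum $t_VY$ is finite, and naturally*
$$H^*(t_VY)\cong N(M_V(Y)).$$

For $Y=\mathbb S_p$, the calculation of Adams, Gunawardena and Miller [AGM, CMP] says that
$$t_V\mathbb S_p\text{ is a wedge of }p^{n(n-1)/2}\text{ spheres of dimension }-n.\tag{4.1}$$

Our proof uses the quotient of the additive group by $V$, which also underlies the Singer construction, and Frobenius descent for stratified modules [Gi]. In rank one, a related descent appears in [Ni1].

### Differential operators

Write $v=(y,x)$. Let $D$ be the algebra generated by $R$ and the operators $\partial^\alpha=\partial_y^\epsilon\partial_x^{[a]}$, with divided powers in the $x_i$. For a power $q$ of $p$, write $\alpha<q$ if all $a_i<q$.

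The operators with $\alpha<q$ span, over $R$, the matrix algebra of all endomorphisms of $R$ over the subring of $q$th powers in $S[e^{-1}]$. So every $D$-module decomposes as
$$M=\bigoplus_{\alpha<q}v^\alpha M^{(q)},\qquad M^{(q)}=\bigcap_{0\ne\alpha<q}\ker\partial^\alpha,\tag{4.2}$$
and the functor $M\mapsto M^{(q)}$ is exact. Write $M^\nabla=\bigcap_qM^{(q)}$ for the flat sections.

If $M$ is finitely generated over $R$, then (4.2) shows that its Fitting ideals over $S[e^{-1}]$ are generated by $q$th powers, for every $q$. By Krull's intersection theorem they are $0$ or $(1)$. So $M$ is projective over $S[e^{-1}]$, and by (4.2) also over $R$.

Define
$$N(M)=M\Big/\sum_{\alpha\ne0}\partial^\alpha M .$$
Let $\partial_q$ be the operator $\partial^\alpha$ with the largest $\alpha<q$. By (4.2), it induces an isomorphism
$$M\Big/\sum_{0\ne\alpha<q}\partial^\alpha M\ \cong\ M^{(q)}.\tag{4.3}$$
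So $N$ is a filtered colimit of exact functors, and is exact.

**Lemma 4.2.** *An $R$-$\mathcal A$-module structure on a graded $R$-module is equivalent to a $D$-module structure together with a $D$-linear action of a second copy $\mathcal A'$ of the Steenrod algebra. This equivalence respects $\otimes_R$. If $F$ is a finite-dimensional $\mathcal A$-module, then $R\otimes F$ corresponds, up to natural isomorphism, to $R\otimes F$ with $D$ acting on $R$ and $\mathcal A'$ acting on $F$.*

*Proof.* By Milnor, the points of the dual Steenrod algebra in a graded-commutative ring $T$ form the group $\mathbb G(T)$ of substitutions
$$(s,t)\mapsto\Bigl(s+\sum_{i\ge0}\tau_it^{p^i},\ t+\sum_{i\ge1}\xi_it^{p^i}\Bigr).$$
Let $\mathbb U\subset\mathbb G$ consist of the polynomial substitutions whose coefficients $\tau_i,\xi_i$ are nilpotent. Since $\mathcal A$ is the union of its finite sub-Hopf algebras, $\mathcal A$-modules are representations of $\mathbb U$.

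Put $\Omega=\operatorname{Spec}R$. The group $\mathbb U$ acts on $\Omega$ by substitution in each pair $(y_i,x_i)$. Then $R$-$\mathcal A$-modules are representations of the groupoid $\mathbb U\ltimes\Omega$. Similarly, $D$-modules are representations of the groupoid $\mathcal I$ of pairs $(v,v')$ with $v-v'$ nilpotent. We show that $\mathbb U\ltimes\Omega\cong\mathcal I\times\mathbb U$.

For $v\in\Omega(T)$ put $f_v(t)=t\prod(1-t/x)$, where $x$ runs over the nonzero linear combinations of the $x_i$. This polynomial is additive. Let $\kappa_v$ be the additive polynomial of degree at most $p^{n-1}$ with $\kappa_v(x_i)=y_i$. It exists uniquely, because the Moore determinant divides $e$. Put
$$\varphi_v=(s-\kappa_v(t),\,f_v(t))\in\mathbb G(T).$$
Send an arrow $g\colon v\to v'$ to the pair $\bigl((v,v'),\bar g\bigr)$, where $\bar g=\varphi_{v'}g\varphi_v^{-1}$. This respects composition.

The polynomial substitution $\varphi_{v'}g$ kills every $(y_i,x_i)$. So it has the form $(s-\kappa_v+a,\,a')$, where $a,a'$ are additive polynomials vanishing at the $x_i$. Division with remainder writes $a$ and $a'$ as additive polynomials in $f_v$. Thus $\bar g$ is polynomial. It is the identity modulo nilpotents, so $\bar g\in\mathbb U$.

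Conversely, given $(v,v')\in\mathcal I$ and $\bar g\in\mathbb U$, write $g=\varphi_{v'}^{-1}\bar g\varphi_v=(s+a,\,t+w)$. Then $\delta=f_{v'}(w)$ is a polynomial with nilpotent coefficients. So $w=f_{v'}^{-1}(\delta)=\sum c_i\delta^{p^i}$ is a finite sum. It follows that $a$ is polynomial too, and $g\in\mathbb U$. The point $g(y_i,x_i)$ is a zero of $\varphi_{v'}$, congruent to $(y_i',x_i')$ modulo nilpotents. Since $f_{v'}$ has derivative $1$, the two points are equal. Thus $gv=v'$, which proves the isomorphism of groupoids.

If $F$ is finite-dimensional, all of $\mathbb G$ acts on $F$. The automorphisms $\varphi_v$ of $T\otimes F$ intertwine $g$ with $\bar g$, which gives the last assertion. ∎

In particular $N(M\otimes F)\cong N(M)\otimes F$ as $\mathcal A'$-modules. Also, $M_V(Y)$ is projective over $R$. Since $\mathbb F_p\otimes Y$ is built from finitely many trivial modules, we obtain the Künneth formula
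$$M_V(Y\otimes Y')\cong M_V(Y)\otimes_RM_V(Y').$$

**Lemma 4.3.** *Naturally in $M$, $\operatorname{Tor}^{\mathcal A}(\mathbb F_p,M)\cong\operatorname{Tor}^{\mathcal A'}(\mathbb F_p,N(M))$.*

*Proof.* Lemma 4.2 identifies the smash product $R\rtimes\mathcal A$ with $D\otimes\mathcal A'$. Let $\mathfrak a$ be the right ideal generated by the augmentation ideal $\mathcal A^+$. Let $\mathfrak b$ be the right ideal generated by $\mathcal A'^+$ and the $\partial^\alpha$ with $\alpha\neq0$. We claim that $\mathfrak a=\mathfrak b$.

Both have $R$ as a linear complement, so it suffices to prove $\mathfrak a\subset\mathfrak b$. Since $\mathcal A'$ acts trivially on $R$, this says that each $\theta\in\mathcal A^+$ acts on $R$ by an operator in $\sum_{\alpha\ne0}\partial^\alpha D$. By the Cartan formula we may assume $n=1$.

Let $\operatorname{res}$ take the coefficient of $yx^{-1}$, or of $x^{-1}$ if $p=2$. It kills $\partial^\alpha R$ for $\alpha\ne0$. It kills $\mathcal A^+R$, because $\binom{pi}{i}\equiv0\pmod p$ for $i>0$. Write $\theta=r+\sum_{\alpha\ne0}\partial^\alpha r_\alpha$ with $r,r_\alpha\in R$. Then $\operatorname{res}(rR)=0$, so $r=0$. This proves the claim.

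Hence $\mathbb F_p\otimes_{\mathcal A}M=\mathbb F_p\otimes_{\mathcal A'}N(M)$. A free $R\rtimes\mathcal A$-module is free over $\mathcal A$, and $N$ sends it to a free $\mathcal A'$-module. Now apply the exact functor $N$ to a free resolution. ∎

**Lemma 4.4.** *For finite $Y$, the space $N(M_V(Y))$ is finite-dimensional.*

*Proof.* Let $M=M_V(Y)$, and let $M_0\subset M$ be the image of $H^*(Y_{hV})$. It is $\mathcal A$-stable and finitely generated over $R_0$. We first show that
$$\partial^\alpha M_0\subset e^{-3|\alpha|}M_0.\tag{4.4}$$

The Taylor series $\sum h^\alpha\partial^\alpha m$ is given by the action of $g=\varphi_{v+h}^{-1}\varphi_v=(s+a,\,t+w)$. So it is a sum of Steenrod operations on $m$, multiplied by monomials in the coefficients of $g$. Put $h=e^3z$ and $\mathfrak m=(z)\subset R_0[[z]]$. It suffices to show that the coefficients of $a$ and $w$ lie in $\mathfrak m$.

The coefficients of $\varphi_v$ lie in $e^{-1}R_0$. Those of $\varphi_{v+h}$ therefore differ from them by elements of $e\mathfrak m$. We have
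$$f_{v+h}(w)=f_v-f_{v+h},\qquad a=(\kappa_{v+h}-\kappa_v)+\kappa_{v+h}(w).$$
Solve the first equation by iteration. Since $e^{-1}(e\mathfrak m)^p\subset e\mathfrak m^2$, the coefficients of $w$ lie in $e\mathfrak m$. Then those of $a$ lie in $\mathfrak m$. This proves (4.4).

Now we count dimensions, as in Bernstein's theory of holonomic modules. Let $W\subset M$ be a finite-dimensional graded subspace. For large $q$ it lies in $e^{-q}M_0$, in degrees at most $q$. Since $\partial_q$ commutes with $e^q$, (4.4) gives
$$\partial_qW\subset e^{-(3n+1)q}M_0.$$
By (4.2), the $q^n$ subspaces $x^a\partial_qW$ with all $a_i<q$ are independent. After multiplication by $e^{(3n+1)q}$, they lie in $M_0$ in degrees at most $c_1q$. That part of $M_0$ has dimension at most $c_2q^n$. Here $c_1,c_2$ depend on neither $W$ nor $q$.

So $\dim\partial_qW\le c_2$. By (4.3), the image of $W$ in $N(M)$ has dimension at most $c_2$. ∎

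*Proof of Proposition 4.1.* We use the inverse limit Adams spectral sequence [CMP; LR, Proposition 2.2]. For a tower $(Y_j)$ of bounded below spectra of finite type mod $p$, it has $E_2=\operatorname{Ext}_{\mathcal A}(\operatorname{colim}H^*Y_j,\mathbb F_p)$ and converges strongly to the homotopy of the $p$-completed limit.

Put $N_Y=N(M_V(Y))$. For a finite spectrum $K$, Lemmas 4.2 and 4.3 give
$$\operatorname{Ext}_{\mathcal A}(N_Y\otimes H^*K,\mathbb F_p)\Longrightarrow\pi_*(t_VY\otimes K).$$
Taking $K=\mathbb S_p$ and using Lemma 4.4 shows that $t_VY$ is bounded below.

Now let $K$ be a high skeleton of the Eilenberg–Mac Lane spectrum $\mathbb F_p$. In a range tending to infinity, $N_Y\otimes H^*K$ agrees with the free module $N_Y\otimes\mathcal A$. In that range the spectral sequence is concentrated on the zero line. It identifies $H_*(t_VY)$ naturally with the dual of $N_Y$. Since $t_VY$ is also $p$-complete, it is finite. ∎

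## 5. Geometric fixed points of arbitrary actions

For a $\Gamma$-spectrum $Y$, let $\beta Y=F(E\Gamma_+,Y)$ be the associated cofree genuine spectrum. Write $\Phi^KY$ for $\Phi^K\beta Y$ with its action of $W_\Gamma K=N_\Gamma(K)/K$. This functor is exact and lax monoidal.

It vanishes if $K$ is not a $p$-group. Indeed, the Dress idempotent of the $p$-local Burnside ring supported on the $p$-subgroups acts invertibly on $\beta Y$, and acts as zero on $\Phi^K$.

We follow Carlsson's induction [Ca]. Let $P\neq1$ be a $p$-group, with Frattini subgroup $\operatorname{Fr}P$. Let $U$ be the sum of the nontrivial characters of $P/\operatorname{Fr}P$. Then $U^P=0$, and $U^L\ne0$ for $L<P$. Hence
$$\Phi^PY=\operatorname{colim}_j\,(S^{jU}\otimes Y)^{hP}.\tag{5.1}$$

For a genuine $P$-spectrum $E$, let $E_{<P}$ be the fibre of $E\to S^{\infty U}\otimes E$. Put $\Theta E=\Sigma\lim_j(S^{-jU}\otimes E_{<P})^P$. There is a fibre sequence
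$$F(S^{\infty U},E)^P\to\Phi^PE\to\Theta E.\tag{5.2}$$
The first term vanishes if $E$ is cofree. Isotropy separation gives $\Theta E$ a natural finite filtration, with layers
$$\Sigma\lim_j\,\bigl(S^{-jU^L}\otimes\Phi^LE\bigr)_{hW_PL}$$
indexed by the conjugacy classes of subgroups $L<P$. Larger subgroups appear as quotients.

Suppose that $L\not\supset\operatorname{Fr}P$ and that $\Phi^LE$ is finite. Every elementary abelian subgroup $K/L\le W_PL$ has $K\ne P$. So $U^K\ne0$, and the Euler class of $U^L$ restricts to zero on $K/L$. By Quillen's theorem [Qu], this Euler class is nilpotent. The colimit of the cohomology groups of the tower is then zero. So the layer vanishes, by the inverse limit Adams spectral sequence.

**Proof of Theorem C(1).** By induction, $\Phi^LY$ is finite for $L<P$. The discussion above shows that
$$\Phi^PY\text{ has a natural finite filtration with layers }\ \Sigma\,t_{P/L}(\Phi^LY),\quad \operatorname{Fr}P\le L<P.\tag{5.3}$$
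These layers are finite by Proposition 4.1. ∎

Let $Z$ have order $p$. Call a finite $Z$-spectrum $Y$ *$Z$-free* if $Y_{hZ}$ is finite. Such spectra form a thick subcategory.

**Lemma 5.1.** *Let $P$ be a $p$-group.*

1. *If a finite $(P\times Z)$-spectrum $Y$ is $Z$-free, so is $\Phi^PY$.*
2. *If $Z$ is central in $P$ and a finite $P$-spectrum $Y$ is $Z$-free, then $\Phi^PY=0$.*

*Proof.* (1) By (5.3) and induction, it suffices to show that $t_VY$ is $Z$-free when $P=V$ is elementary abelian. Let $\eta$ be a faithful character of $Z$, with Euler class $z$. Put $Y_m=(Y\otimes S(m\eta)_+)_{hZ}$.

By the Gysin sequence, the cokernel of $H^*_V(Y_{hZ})\to H^*_V(Y_m)$ is the kernel of $z^m$ on $H^*_{V\times Z}(Y)$. The transition maps are multiplication by $z$. This tower is pro-zero, because the module is noetherian. By Proposition 4.1, the cokernels of
$$H^*t_V(Y_{hZ})\to H^*t_VY_m=H^*\bigl((t_VY\otimes S(m\eta)_+)_{hZ}\bigr)$$
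are also pro-zero. In each degree, the target stabilizes to $H^*((t_VY)_{hZ})$. So the latter is a quotient of the finite-dimensional space $H^*t_V(Y_{hZ})$.

(2) We show that each layer in (5.3) vanishes. If $Z\le L$, then $\Phi^LY=0$ by induction. Otherwise $\Phi^LY$ is $Z$-free by (1). Write $P/L=V'\times Z$. Then $H^*_{P/L}(\Phi^LY)$ is finitely generated over $H^*(V')$. So $M_{P/L}(\Phi^LY)$ is a torsion module. Being projective, it is zero. ∎

**Lemma 5.2.** *Let $Q$ be a $p$-group. Let $E$ be a finite ring spectrum with $(G\times Q)$-action, perfect as an $\mathbb S_p[G]$-module. There is an equivalence of rings*
$$\Phi^Q(E^{hG})\simeq\prod_{[\alpha\colon Q\to G]}(\Phi^{Q_\alpha}E)^{hC_G(\alpha Q)}.$$

*Proof.* For a genuine $(G\times Q)$-spectrum $E'$, the counit $\operatorname{Inf}(E'^G)\to E'$ induces a lax monoidal transformation
$$\Phi^Q(E'^G)\to\prod_{[\alpha]}(\Phi^{Q_\alpha}E')^{C_G(\alpha Q)}.$$
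Both sides preserve colimits. On $G$-free orbits it is an equivalence, by the Adams isomorphism and (3.2). So it is an equivalence for all $G$-free $E'$.

By Lemma 5.1(2), $\Phi^KE=0$ whenever $K\cap G\ne1$. Hence $E'=\beta E$ is $G$-free. Then $\Phi^{Q_\alpha}E'$ is a genuine ring spectrum that is free for $C=C_G(\alpha Q)$. Its Tate construction is an algebra over $(\widetilde{E}C\otimes\Phi^{Q_\alpha}E')^C=0$. So its fixed points and homotopy fixed points agree. ∎

## 6. Detection on cyclic subgroups

Call a $P$-spectrum *cellular* if it lies in the thick subcategory generated by the $\mathbb S_p[P/Q]$. The Segal conjecture, proved by Carlsson [Ca], says that compact genuine $P$-spectra over $\mathbb S_p$ are cofree. So if $Y$ is cellular, then $\beta Y$ is compact and each $\Phi^LY$ is cellular. Moreover, for $L\trianglelefteq K$ and any $Y'$,
$$\Phi^KY\simeq\Phi^{K/L}\Phi^LY,\qquad \Phi^LY\otimes\Phi^LY'\simeq\Phi^L(Y\otimes Y').\tag{6.1}$$

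### Groups of order $p$

Let $V=C_p$. For $\lambda\in\mathbb Z_p$, let $x^\lambda R$ be the rank one $D$-module with $\partial_x^{[a]}x^\lambda=\binom\lambda a x^{\lambda-a}$, with trivial $\mathcal A'$-action. Up to shift it depends only on $\lambda\in\mathbb Z_p/\mathbb Z$.

The operators $x^a\partial_x^{[a]}$ span the algebra of locally constant functions $\mathbb Z_p\to\mathbb F_p$. So they are simultaneously diagonalizable on finite-dimensional modules. Apply this to the homogeneous components of $\ker\partial_y$ and use Lemma 4.2. For finite $Y$ we get
$$M_V(Y)\cong\bigoplus_{\lambda\in\mathbb Z_p/\mathbb Z}x^\lambda R\otimes F_\lambda,\tag{6.2}$$
with finite-dimensional $\mathcal A$-modules $F_\lambda$, almost all zero. The $\lambda$ with $F_\lambda\ne0$ are the *exponents* of $Y$.

The monomial $x^\mu$ is a multiple of some $\partial_x^{[a]}x^{\mu+a}$ with $a>0$, unless $\mu=-1$. So $N(x^\lambda R)\ne0$ exactly when $\lambda\in\mathbb Z$. By Proposition 4.1,
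$$Y^{tV}=\Sigma t_VY\text{ is nonzero if and only if $0$ is an exponent of }Y.\tag{6.3}$$

For any $p$-group $P$, let $\operatorname{Sph}(P)=[BP,BSL_1\mathbb S_p]$ be the group of $P$-actions on $\mathbb S_p$ by maps of degree one. It is an inverse limit of finite abelian $p$-groups, hence naturally a $\mathbb Z_p$-module. So a virtual complex representation $\rho$ of dimension zero defines spheres $S^{\mu\rho}$ for all $\mu\in\mathbb Z_p$.

For $P=V$, suppose that $\rho$ contains $m$ nontrivial characters, counted with sign. Then $S^{\mu\rho}$ has exponent $m\mu$, or $2m\mu$ if $p=2$. This follows from the Steenrod operations on the Thom class for integral $\mu$, by continuity. The group $\mathbb Z_p/\mathbb Z$ is divisible, so we can choose $\zeta_\lambda\in\operatorname{Sph}(V)$ with any given exponent $\lambda$.

**Lemma 6.1.** *Let $Y$ be a finite $\mathbb S$-module with $C_p$-action, and put $Y_\lambda=(\zeta_\lambda^{-1}\otimes Y)^{tC_p}$. Then $Y_\lambda\neq0$ exactly for the exponents of $Y$. The natural ring map*
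$$\operatorname{End}_{\mathbb S}(Y)^{tC_p}\to\prod_\lambda\operatorname{End}_{\mathbb S}(Y_\lambda)$$
*is an equivalence.*

*Proof.* The first claim is (6.3). Each $Y_\lambda$ is finite, so (5.1) gives a map
$$\bigoplus_\lambda\zeta_\lambda\otimes Y_\lambda\to S^{jU}\otimes Y$$
for large $j$. It is an equivalence on every $(-)_\mu$, by (6.3) and $\mathbb S^{tC_p}\simeq\mathbb S$. So its cofibre has $M_V=0$. The same holds for the cofibre of $Y\to S^{jU}\otimes Y$.

Consider the map $\operatorname{Hom}(Y',Y'')^{tC_p}\to\prod_\lambda\operatorname{Hom}(Y'_\lambda,Y''_\lambda)$. It is exact in each variable. Both sides vanish if either variable has $M_V=0$, by the Künneth formula. It is an equivalence when $Y'$ and $Y''$ are among the $\zeta_\lambda\otimes\mathbb S$. Hence it is an equivalence for $Y'=Y''=Y$. ∎

### The inductive step

The next proposition implies Theorem C(2), by induction on $|P|$.

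**Proposition 6.2.** *Let $P\ne1$ be a $p$-group. Let $Y$ be a finite $P$-spectrum that is cellular on all proper subgroups. If $P$ is cyclic, assume also that $\Phi^{\operatorname{Fr}P}Y$ has no nonzero exponent. Then $Y$ is cellular.*

*Proof.* We use induction on $|P|$. The spectra satisfying the hypotheses form a thick subcategory $\mathcal Y$. It is closed under tensor products and duals, and contains the cellular spectra. It suffices to prove
$$Y\in\mathcal Y\text{ and }\Phi^PY=0\quad\Longrightarrow\quad\Phi^P(Y\otimes Y^*)=0.\tag{6.4}$$

Indeed, let $Y\in\mathcal Y$. Since $\Phi^PY$ is finite, (5.1) gives a map $\Phi^PY\to S^{jU}\otimes Y$, with trivial action on the source. Its cofibre $Y'$ has $\Phi^PY'=0$. By (6.4) and (5.1), the map $Y'\to S^{mU}\otimes Y'$ is null for large $m$. So $Y'$ is a retract of $S(mU)_+\otimes Y'$. This is built from inductions of restrictions to proper subgroups, so it is cellular. Hence $Y'$ and $Y$ are cellular.

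**Step 1: reduction to elementary abelian groups.** Put $V=P/\operatorname{Fr}P$, and let $E$ be the genuine $V$-spectrum $\Phi^{\operatorname{Fr}P}\beta Y$. The layers with $L\not\supset\operatorname{Fr}P$ vanish, so $\Theta\beta Y\simeq\Theta E$. The map from $E$ to its cofree completion is an equivalence on proper subgroups, by (6.1). So it is an equivalence on $\Theta$. Now (5.2) gives
$$\Phi^PY\simeq\Phi^V\Phi^{\operatorname{Fr}P}Y\qquad(Y\in\mathcal Y).$$
Since $\Phi^{\operatorname{Fr}P}$ is monoidal on $\mathcal Y$, it suffices to prove (6.4) for $P=V$.

If $V$ has rank one, $\Phi^VY=0$ forces $M_V(Y)=0$ by (6.3), and (6.4) follows. So assume that $V$ has rank $n\ge2$.

**Step 2: formal neighbourhoods.** For $1<L<V$, put $\psi_L=\Phi^{V/L}\Phi^L$ and $\hat R_L=\pi_{-*}\psi_L\mathbb F_p$. Choosing a complement to $L$ shows that $\hat R_L=\Lambda(y)\otimes\hat S_L$, where $\hat S_L$ is obtained from $S$ in three steps:

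- invert the linear forms that are nonzero on $L$;
- complete, degree by degree, at the ideal of the linear forms vanishing on $L$;
- invert the nonzero linear forms vanishing on $L$.

Thus $\hat R_L$ is flat over $R$ and over the corresponding ring $R_{V/L}$. It is an algebra in $R$-$\mathcal A$-modules. It is free on the $v^\alpha$, $\alpha<q$, over the $q$th powers in $\hat S_L$. So $D$ acts on it in the evident way, and its flat sections are the elements that are $q$th powers for all $q$. Considering leading forms gives $\hat R_L^\nabla=\mathbb F_p$.

Note that $M_V(Y)=\pi_{-*}\Phi^V(Y^*\otimes\mathbb F_p)$. We compute $\pi_{-*}\psi_L(Y^*\otimes\mathbb F_p)$ in two ways, first directly and then using (6.1) for $L$. Finite $\mathbb F_p$-modules with an action of a $p$-group are built from the trivial module. So both computations are flat base changes, and we obtain an isomorphism of $R$-$\mathcal A$-modules
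$$M_V(Y)\otimes_R\hat R_L\ \cong\ M_{V/L}(\Phi^LY)\otimes_{R_{V/L}}\hat R_L .\tag{6.5}$$

If $M_V(Y)=0$, then $M_V(Y\otimes Y^*)=0$. By (6.5) and projectivity, all layers of (5.3) for $Y\otimes Y^*$ then vanish. It therefore remains to prove that $M_V(Y)\ne0$ implies $\Phi^VY\ne0$.

**Step 3: $M=M_V(Y)$ is a trivial $D$-module, and $\Phi^LY$ is cellular for $1<L<V$.** For a hyperplane $K$ with equation $x_K$, let $\hat R_K^+\subset\hat R_K$ be the subring of elements without pole along $x_K$.

We use the following observation. Let $M'$ be a graded $D$-module, finitely generated over $R$. Suppose that each $M'\otimes_R\hat R_K$ has a basis whose $\hat R_K^+$-span is stable under all $\partial^\alpha$. Then $M'=R\otimes M'^\nabla$.

To see this, let $\bar M\subset M'$ consist of the elements lying in all these spans. It is stable under $R_0$ and the $\partial^\alpha$, and $\bar M[e^{-1}]=M'$. Embed $M'$ in a finite free $S[e^{-1}]$-module. The coordinates of elements of $\bar M$ have bounded poles, so the degrees in $\bar M$ are bounded below. The decomposition (4.2) holds also for $\bar M$. For a given element and large $q$, its components are flat for degree reasons. This proves the observation.

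By (6.2) and (6.5), $M\otimes_R\hat R_K$ is a sum of $D$-modules $x_K^\lambda\hat R_K$, where $\lambda$ runs over the exponents of $\Phi^KY$.

Suppose $n\ge3$. For $L$ of order $p$, the group $V/L$ is not cyclic, so $\Phi^LY$ is cellular by induction. By (6.1) the same then holds for all $1<L<V$. All exponents are therefore zero, and the observation applies to $M$.

Suppose $n=2$. Say that an element has *weight* $\mu\in\mathbb Z_p$ if each operator $\sum_{|a|=j}x^a\partial_x^{[a]}$ acts on it by $\binom\mu j$. The module $x_K^\lambda\hat R_K$ is spanned by elements with weights in $\lambda+\mathbb Z$. Since $M$ embeds in $M\otimes_R\hat R_K$, it splits by weight as $\bigoplus M_\lambda$, over $\lambda\in\mathbb Z_p/\mathbb Z$. For every $K$, the module $M_\lambda\otimes_R\hat R_K$ is a sum of copies of $x_K^\lambda\hat R_K$.

The observation applies to the twist of $M_\lambda$ by $\prod_Kx_K^{-\lambda}$, so this twist is trivial. There are $p+1$ hyperplanes, so its weights lie in $-p\lambda+\mathbb Z$. If $M_\lambda\ne0$, it follows that $p\lambda=0$. The group $\mathbb Z_p/\mathbb Z$ has no $p$-torsion, so $\lambda=0$. Thus $M$ is trivial, and each $\Phi^KY$ is cellular by the rank one case.

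**Step 4: the top homology survives.** Put $F=M^\nabla$, and assume $F\ne0$. By Step 3, $M\cong R\otimes F$, and the right side of (6.5) is $H^*(\psi_LY)\otimes\hat R_L$. Taking flat sections gives isomorphisms
$$F\cong H^*(\psi_LY)\qquad(1<L<V).\tag{6.6}$$
For $L<K$, these are compatible with the canonical equivalence $\psi_LY\simeq\psi_KY$ of (6.1). Indeed, the two identifications agree after extending scalars to $\pi_*\Phi^{V/K}\Phi^{K/L}\Phi^L\mathbb F_p$. This ring is an iterated completion of the kind in Step 2, so it is nonzero.

Let $d$ be the top degree of $F$. By Proposition 4.1 and (4.1), a layer of (5.3) with $V/L$ of rank $j$ has homology in degrees at most $d+1-j$. The layers with $j=1$ are the $\psi_KY$. Hence $H_d(\Phi^VY)$ surjects onto the kernel of the first boundary map
$$\delta\colon\bigoplus_{[V:K]=p}H_d(\psi_KY)\longrightarrow\bigoplus_{[V:L]=p^2}H_{d-2}\bigl(t_{V/L}\Phi^LY\bigr).$$

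If $n=2$, the source has dimension $(p+1)\dim F^d$ and the target has dimension $p\dim F^d$. So the kernel is nonzero.

If $n\ge3$, the $L$-component of $\delta$ is, by naturality, the boundary map of (5.3) for the $V/L$-spectrum $\Phi^LY$. So it kills the image of
$$H_d(\psi_LY)\to\bigoplus_{K\supset L}H_d(\psi_KY).$$
By the compatibility of (6.6), a nonzero linear form on $F^d$ defines a nonzero element of $\ker\delta$.

In both cases $\Phi^VY\ne0$. ∎

## 7. From spherical to splendid equivalences

Let $X$ be an invertible $(\mathbb S[G]b,\mathbb S[H]c)$-bimodule. It is perfect on each side, and $\bar X=k\otimes_{\mathbb S}X$ is a two-sided tilting complex. We show that $\bar X$ is isomorphic in the derived category to a splendid Rickard complex. This completes the proof of Theorem A.

The spectrum $X$ need not be cellular. We first correct it by a $p$-adic sphere on a defect group.

Let $P$ be a defect group of $c$, let $i\in(kHc)^P$ be a source idempotent, and let $\mathcal F$ be the associated fusion system. We use three standard facts [Li, §§6.4, 8.7].

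1. The bimodule $kHc$ is a summand of $kHi\otimes_{kP}ikH$.
2. We have $ikHi\cong kT$ for a $(P\times P)$-set $T$ whose stabilizers are graphs of morphisms in $\mathcal F$.
3. For $Q\le P$, the idempotent $\operatorname{Br}_Q(i)$ lies in a single block $f_Q$ of $kC_H(Q)$. The morphisms of $\mathcal F$ are the conjugations in $H$ that respect these blocks. If $Q$ is fully centralized, $\operatorname{Br}_Q(i)$ is a full idempotent of $kC_H(Q)f_Q$.

By the Segal conjecture, the objects of $\mathcal C(\Gamma)$ are cofree, so $u$ is fully faithful on $\mathcal C(\Gamma)$. We omit $u$ from the notation. Let $I\in\mathcal H(H,P)$ lift $kHi$. For $\xi\in\operatorname{Sph}(P)$ put
$$X_\xi=(X\otimes_{\mathbb S[H]}I)\otimes\xi .$$
This is a finite $(G\times P)$-spectrum, perfect over $\mathbb S[G]$ and over $\mathbb S[P]$. Call $\xi$ *stable* if $\sigma^*\xi\simeq\xi|_Q$ for every $\sigma\in\operatorname{Hom}_{\mathcal F}(Q,P)$.

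**Proposition 7.1.** *There is a stable $\xi$ such that $X_\xi\in\mathcal C(G,P)$.*

*Proof.* We construct, by induction on $r$, a stable $\xi$ such that $X_\xi$ is cellular on all cyclic $p$-subgroups of order at most $p^r$. For $r=0$ take the trivial sphere. Suppose that $\xi$ works for $r-1$.

Let $K$ be cyclic of order $p^r$ with $K\cap G\neq1$. If $r=1$ then $M_K(X_\xi)=0$. If $r>1$ then $\Phi^{\operatorname{Fr}K}X_\xi=0$ by Lemma 5.1. In either case there are no exponents, whatever the twist, and Proposition 6.2 applies.

The remaining subgroups are the graphs $Q_\alpha$, where $Q\le P$ is cyclic of order $p^r$. Choose $Q$ fully centralized in its $\mathcal F$-conjugacy class, and consider the $(G\times Q)$-spectrum
$$X'=\bigoplus_{\sigma\in\operatorname{Hom}_{\mathcal F}(Q,P)}\sigma^*X_\xi .$$
Since $X$ is invertible and $\xi$ is stable, there is an equivalence of rings with $Q$-action
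$$\operatorname{End}_{\mathbb S[G]}(X')\simeq\operatorname{End}_{\mathbb S[H]}\Bigl(\bigoplus_\sigma\sigma^*I\Bigr).$$
The right side lies in $\mathcal H(Q)$. On that category, $\pi_0\Phi^Q(-)/p$ is the Brauer construction of the linearization.

By fact 3, $\sigma^*kHi\cong kHi_\sigma$ for a conjugate $i_\sigma$ of $i$ with $\operatorname{Br}_Q(i_\sigma)$ in the block $f_Q$. So, up to passing to the opposite ring, $\pi_0\Phi^Q\operatorname{End}_{\mathbb S[G]}(X')/p$ is
$$\bigoplus_{\sigma,\sigma'}\operatorname{Br}_Q(i_\sigma)\,kC_H(Q)\,\operatorname{Br}_Q(i_{\sigma'}).$$
This ring is Morita equivalent to the block $kC_H(Q)f_Q$. Hence $\pi_0\Phi^Q\operatorname{End}_{\mathbb S[G]}(X')$ has no nontrivial central idempotent.

On the other hand, put $Y_\alpha=\Phi^{\operatorname{Fr}Q_\alpha}X'$. The spectrum $X'$ is cellular on $\operatorname{Fr}Q_\alpha$. The equivalence in Step 1 of Proposition 6.2 used only cellularity on proper subgroups. Together with (6.1), it gives
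$$\Phi^{Q_\alpha}\operatorname{End}_{\mathbb S}(X')\simeq\operatorname{End}_{\mathbb S}(Y_\alpha)^{tC_p}.$$
Lemmas 5.2 and 6.1 now give an equivalence of rings
$$\Phi^Q\operatorname{End}_{\mathbb S[G]}(X')\simeq\prod_{[\alpha],\,\lambda}\operatorname{End}_{\mathbb S[C_G(\alpha Q)]}\bigl((Y_\alpha)_\lambda\bigr).$$
So only one $(Y_\alpha)_\lambda$ is nonzero. Thus a single exponent $\lambda(Q)$ occurs for $X_\xi$, over all graphs of all $\mathcal F$-conjugates of $Q$.

We remove this exponent. Let $\rho$ be the class function on $P$ equal to $|P|$ on the generators of the $\mathcal F$-conjugates of $Q$, and zero elsewhere. Its inner products with irreducible characters are Galois-invariant algebraic integers. So $\rho$ is an $\mathcal F$-stable virtual character of degree zero.

It restricts to zero on all other cyclic subgroups of order at most $p^r$. On $Q$, and likewise on its conjugates, it is inflated from the virtual character
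$$\tfrac{|P|}p\,(p\cdot1-\mathrm{reg})$$
of $Q/\operatorname{Fr}Q$. So tensoring $\xi$ with the stable sphere $S^{\mu\rho}$ changes $\lambda(Q)$ by a fixed nonzero integer multiple of $\mu$. It changes nothing over the other cyclic subgroups of $P$ of order at most $p^r$.

Since $\mathbb Z_p/\mathbb Z$ is divisible, we can make $\lambda(Q)=0$. Do this for each class. Proposition 6.2 then completes the induction.

By Theorem C(2), the resulting $X_\xi$ is cellular on a Sylow $p$-subgroup of $G\times P$. It is a retract of the spectrum induced from that restriction. As an $\mathbb S$-module, it is also a retract of $\mathbb S\otimes_{\mathbb S_p}X_\xi$, because $\mathbb S$ is étale. So $X_\xi\in\mathcal C(G\times P)$.

By Lemma 5.1, its geometric fixed points vanish at every subgroup that meets $G$ or $P$ nontrivially. Being compact, it therefore lies in $\mathcal C(G,P)$. ∎

**End of the proof of Theorem A.** By fact 2, $I^*\circ I\simeq\mathbb ST$. Hence
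$$X_\xi^*\circ X_\xi\simeq\mathbb ST\otimes(\xi^{-1}\boxtimes\xi)\simeq\mathbb ST.$$
The last equivalence holds because, by stability, $\xi^{-1}\boxtimes\xi$ is trivial on every stabilizer of $T$. Put
$$C'=\ell(X_\xi)\otimes_{kP}ikH\ \in K^b(\mathcal P(G,H)).$$
By (2.3), the complex of bimodules $\operatorname{End}_{kG}(C')\cong C'^*\otimes_{kG}C'$ is homotopy equivalent to a bimodule $E$ in degree zero. The terms of $C'$ are projective over $kG$. So the endomorphism rings of $C'$ in the homotopy category and in the derived category of $k[G\times H]$ are both $E^H$.

Since $k\otimes\xi$ is the trivial module, in the derived category we have
$$C'\cong\bar X\otimes^{\mathbf L}_{kH}(kHi\otimes_{kP}ikH).$$
By fact 1, this has $\bar X$ as a summand. The corresponding idempotent is therefore defined in the homotopy category. It splits off a complex $C\in K^b(\mathcal P(G,H))$ with $C\cong\bar X$ in the derived category. Replacing $C$ by $bCc$, we may assume that its terms lie in the two blocks.

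The complex $C^*\otimes_{kG}C$ is a homotopy summand of $E$. So it is homotopy equivalent to its homology $kHc$.

For the other side we use Rickard's argument [Ri]. Since $C$ is tilting, the adjunction maps
$$kGb\to C\otimes_{kH}C^*\to kGb$$
are quasi-isomorphisms. So $C\otimes_{kH}C^*\cong kGb\oplus C''$ for some complex $C''$. Tensoring with $C$ gives $C\simeq C\oplus(C''\otimes_{kG}C)$. By the Krull–Schmidt theorem, $C''\otimes_{kG}C\simeq0$. Then $C''$ is a summand of $C''\otimes_{kG}C\otimes_{kH}C^*\simeq0$.

Hence $C$ is a splendid Rickard complex. ∎
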